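# Optimal effective nonvanishing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We replace the Seshadri hypothesis in de Cataldo's nonvanishing theorem by a condition on degrees: $L^d\cdot Z\ge\lambda_1\cdots\lambda_d$ for the $d$-dimensional subvarieties $Z$ through the point, with $\sum 1/\lambda_d<1$. This condition is best possible for every nondecreasing sequence $\lambda$. Applications are given to nef vector bundles and to lattice points in convex bodies. For higher jets at general points we prove a version with a logarithmic loss.

## 0. Introduction

De Cataldo's Effective Nonvanishing Theorem [dC, Theorem 2.2] extends a theorem of Kollár [Ko1, 3.2] to several points and higher jets. It concerns a surjective morphism $g:Y\to S$, with $\dim S=n$, and an adjoint line bundle
$$N\equiv K_Y+\Delta+M+g^*(L_1+\dots+L_q).$$
It states that $g_*N$ generates $s_j$-jets at given points $x_j$ of a suitable open set if the Seshadri constants satisfy $\epsilon(L_j,x_j)>n+s_j$. For one very general point and a multiple $mL$ of a nef and big line bundle, [EKL] turns this into $m>n(n+s)$, and [Ba] lowers the bound slightly. Log canonical pairs are treated in [DM].

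Our aim is to find the optimal numerical hypothesis. Put
$$\tau(L,x)=\inf\Big\{\sum_{d=1}^n\frac1{\lambda_d}\ :\ \lambda_d>0,\ \ L^d\cdot Z\ge\lambda_1\cdots\lambda_d\ \text{ for all } Z\ni x,\ d=\dim Z\ge1\Big\}.$$
The main result, Theorem 2.1, says that for $s_j=0$ the conclusion holds at prescribed points as soon as $\tau(L_j,x_j)<1$. Example 2.2 shows that this is sharp for every nondecreasing sequence $\lambda$.

Three earlier criteria are special cases.

- Taking $\lambda_d=\epsilon(L,x)$ gives de Cataldo's condition $\epsilon(L,x)>n$.
- Kollár's form [Ko3, §§5–6] of the Angehrn–Siu theorem [AS] requires $L^d\cdot Z>c_d^d$ and $\sum d/c_d\le1$. At a nonsingular point, and for nondecreasing $c_d$, we remove the factor $d$.
- Taking $g$ to be the identity and $\lambda_d=n+1$ gives Fujita's freeness conjecture. It was proved by OpenAI [OAI], after Han [Han] obtained a linear bound.

Unequal $\lambda_d$ give more. For instance, let $h_n=1+\frac12+\dots+\frac1n$. Then $L^d\cdot Z\ge d!\,c^d$ suffices when $c>h_n$, so curves need only have degree about $\log n$. On toric varieties this yields the Kannan–Lovász conjecture on covering radii, with its best constant.

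The proof rests on divisors made from bases of linear systems [FO]. From [OAI] we take two ideas: to optimize over all bases, and to pass from a general point of a centre to a special one by the properness of flag varieties. We combine them with the deficit of Ein and Helmke [Ein], [He], here given weights, and with bases adapted to two filtrations at once, as in [AZ]. The theorem of [OAI] is not used.

For higher jets we prove the conclusion at general points when $h_n\tau+s/\epsilon<1$. We do not know whether the factor $h_n$ is needed.

§1 collects facts about thresholds and bases. §2 proves the main result, and §3 gives the applications. §4 treats higher jets.

## 1. Notation and preliminaries

We work over $\mathbb C$, and $S$ is a projective variety of dimension $n\ge1$. (Complete varieties are allowed in [dC].) Divisors are $\mathbb Q$-Cartier $\mathbb Q$-divisors. We use multiplier ideals $\mathcal J$ as in [La].

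Singularities are measured only on $S_{reg}$. A *valuation* $u$ is a positive multiple of a divisorial valuation, and $A(u)$ is its log discrepancy. Centres are closed.

A *$\mathbb Q$-ideal* $\mathfrak c$ is a formal product of nonzero ideals with nonnegative rational exponents. Effective divisors are examples. We say that $\mathfrak c$ is *lc at $z$* if $A(u)\ge u(\mathfrak c)$ whenever the centre of $u$ contains $z$. The centres of the valuations giving equality are its *lc centres*. For such a $\mathfrak c$ we put
$$\operatorname{lct}_z(\mathfrak c;\mathfrak a)=\inf\frac{A(u)-u(\mathfrak c)}{u(\mathfrak a)},$$
over those $u$ with $u(\mathfrak a)>0$ whose centre contains $z$. When finite, the infimum is attained on a log resolution.

**Fact 1.1.** (Cf. [DK], [La, 9.5.D].) *Let $\mathfrak c_t$ and $\mathfrak a_t$ be $\mathbb Q$-ideals with fixed exponents, whose factors have generators depending algebraically on $t$.*

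1. *The set of pairs $(z,t)$ such that $\mathfrak c_t$ is not lc at $z$ is closed.*
2. *If every $\mathfrak c_t$ is lc at $x$, then $\operatorname{lct}_x(\mathfrak c_t;\mathfrak a_t)$ takes finitely many values.*

The second assertion follows from resolution in families and noetherian induction.

**Lemma 1.2.** *Let $\mathfrak c$ be lc at $z$, let $Z\ni z$ be an lc centre, and let $0\ne\mathfrak a\subseteq\mathfrak m_z$. Then*
$$\operatorname{lct}_z(\mathfrak c;\mathfrak a+I_Z)\le\operatorname{lct}_z(\mathfrak c;\mathfrak a).$$

*Proof.* Put $\mathfrak c'=\mathfrak c^{1-\delta}$, which is klt at $z$. The summation formula [Ta], [JM] reads
$$\mathcal J\big(\mathfrak c'(\mathfrak a+I_Z)^t\big)=\sum_{\alpha+\beta=t}\mathcal J\big(\mathfrak c'\mathfrak a^\alpha I_Z^\beta\big).$$
If the left side is trivial at $z$, so is one summand. Hence
$$\operatorname{lct}_z(\mathfrak c';\mathfrak a+I_Z)\le\operatorname{lct}_z(\mathfrak c';\mathfrak a)+\operatorname{lct}_z(\mathfrak c';I_Z).$$
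Each term is a minimum of finitely many affine functions of $\delta$. The last one vanishes at $\delta=0$. Let $\delta\to0$. $\square$

**Bases and flags.** Let $W$ be an $r$-dimensional space of sections of a line bundle on a subvariety $Z\subseteq S$. For $0\neq W'\subseteq W$, let $\mathfrak b(W')\subseteq\mathcal O_S$ be the ideal of the base scheme of $W'$, viewed as a subscheme of $S$. It contains $I_Z$. To a basis $\sigma=(\sigma_i)$ and to a complete flag $F=(F_i)$ of $W$ we attach the ideals
$$\mathfrak b_\sigma=\prod_{i=1}^r\mathfrak b(\sigma_i),\qquad \mathfrak b_F=\prod_{i=1}^r\mathfrak b(F_i).$$

A valuation $u$ filters $W$ by the values $u(\mathfrak b(\cdot))$. A basis is *adapted* to a filtration if every step is spanned by basis vectors. Any two filtrations of $W$ have a common adapted basis.

**Lemma 1.3.** *We have $\max_\sigma u(\mathfrak b_\sigma)=\max_Fu(\mathfrak b_F)$, and every basis adapted to $u$ attains the maximum.*

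*Proof.* Let $a_1\ge\dots\ge a_r$ be the jumps of the filtration. Every flag has $u(\mathfrak b(F_i))\le a_i$. Order a basis by decreasing values and let $F$ be the flag it spans. Then $u(\mathfrak b(F_i))=u(\mathfrak b(\sigma_i))$, and this equals $a_i$ if the basis is adapted. $\square$

**The invariant $\tau$.** Let $L$ be nef, and set $\inf\emptyset=\infty$. The following properties will be used freely.

- $\tau(tL,x)=\tau(L,x)/t$.
- $\tau(L,x)\le n/\epsilon(L,x)$, because $L^d\cdot Z\ge\epsilon(L,x)^d\operatorname{mult}_xZ$.
- The augmented base locus $\mathbf B_+(L)$ is the union of the positive-dimensional subvarieties of $L$-degree zero [Bi]. So $\tau(L,x)\le n$ if $L$ is Cartier and $x\notin\mathbf B_+(L)$.

The last fact also shows that if $\tau(L,x)<\infty$, then $L\sim_{\mathbb Q}H+E$ with $H$ ample, $E$ effective and $x\notin E$. For rational $0<\delta<1$ the divisor $L_\delta=(1-\delta)L+\delta H$ is ample, and
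$$L\sim_{\mathbb Q}L_\delta+\delta E,\qquad\tau(L_\delta,x)\le\frac{\tau(L,x)}{1-\delta},\qquad\epsilon(L_\delta,x)\ge(1-\delta)\epsilon(L,x).\tag{1}$$

## 2. An optimal nonvanishing theorem

**Theorem 2.1 (Optimal Nonvanishing).** *Consider the following data.*

1. *A nonsingular projective variety $Y$, and an effective divisor $\Delta$ with simple normal crossing support and $\lfloor\Delta\rfloor=0$.*
2. *A surjective morphism $g:Y\to S$.*
3. *A divisor $M$ on $Y$ which is either nef and $g$-big, or numerically trivial.*
4. *Nef and big divisors $L_1,\dots,L_q$ on $S$, and a Cartier divisor $N\equiv K_Y+\Delta+M+g^*\sum L_j$.*
5. *A dense open set $U\subseteq S_{reg}$ over which $Y$ and all strata of $\Delta$ are smooth, and over which $g_*N$ commutes with base change.*

*Let $x_1,\dots,x_q\in U$ be distinct points with $\tau(L_j,x_j)<1$ for all $j$. Then the natural map*
$$H^0(Y,N)\longrightarrow\bigoplus_{j=1}^q g_*N\otimes\mathcal O_S/\mathfrak m_{x_j}$$
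*is surjective.*

**Example 2.2.** Let $0<\lambda_1\le\dots\le\lambda_n$ be rational, and let
$$P=\Big\{a\in\mathbb R^n_{\ge0}:\sum a_i/\lambda_i\le1\Big\}.$$
Take for $Y=S$ a nonsingular projective toric variety on which $P$ defines a nef and big invariant divisor $L$. Put $\Delta=\lceil L\rceil-L$, $M=0$ and $N=K_S+\lceil L\rceil$. Then $H^0(N)$ is spanned by the characters $z^a$ with $a$ an interior lattice point of $P$.

On a $d$-dimensional subvariety $Z$ meeting the torus, some $d$ of the coordinates are algebraically independent. Counting the monomials in them which are sections of $kL$ gives $L^d\cdot Z\ge\lambda_1\cdots\lambda_d$. Yet $H^0(N)=0$ as soon as $\sum1/\lambda_d\ge1$. So the theorem is sharp for this $\lambda$.

More generally, suppose that $\sum1/\lambda_d+s/\lambda_1\ge1$. Then every interior lattice point has $1\le a_1\le s$, so $\prod_{i=1}^s(z_1\partial_1-i)$ kills all sections. Thus $N$ generates $s$-jets at no point of the torus.

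The proof of the theorem has a cohomological part, which is standard, and a geometric part, Proposition 2.4.

**Lemma 2.3.** *Keep the data 1–5, and let $B$ be effective with $\sum L_j-B$ ample. Suppose that $x\in U$ is an isolated zero of $\mathcal J(B)$ and that $\mathcal J(B)\subseteq\mathfrak m_x^{s+1}$. Then every $s$-jet of $g_*N$ at $x$ comes from a global section. The section can be chosen with zero $s'$-jet at every other $x'\in U$ where $\mathcal J(B)\subseteq\mathfrak m_{x'}^{s'+1}$.*

*Proof.* Put $\mathcal G=g_*(N\otimes\mathcal J(\Delta+g^*B))$. We have $H^1(S,\mathcal G)=0$. If $M$ is nef and $g$-big, this follows from Nadel vanishing, because $M+g^*(\sum L_j-B)$ is nef and big. If $M\equiv0$, apply Kollár's theorem [Ko2, 10.15] on a log resolution. It says that the direct image of a line bundle numerically equivalent to $K+(\text{klt boundary})+(\text{pull-back of an ample divisor})$ has no higher cohomology.

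Over $U$, pulling back a log resolution of $B$ shows that $\mathcal J(\Delta+g^*B)=\mathcal J(B)\mathcal O_Y$. Hence the stalk at $x$ of $g_*N/\mathcal G$ is a direct summand of that sheaf. By base change, $\mathcal G$ lies in $\mathfrak m_x^{s+1}g_*N$ and in each $\mathfrak m_{x'}^{s'+1}g_*N$. Lift a section of $g_*N/\mathcal G$ supported at $x$. $\square$

**Proposition 2.4.** *Let $L$ be ample, $x\in S_{reg}$ and $t_0>\tau(L,x)$. Let $B_0$ be effective and lc at $x$. Then there is an effective $D\sim_{\mathbb Q}tL$, with $t<t_0$, such that $B_0+D$ is lc at $x$ and has $\{x\}$ as an lc centre.*

*Proof.* After rescaling, $L$ is a very ample line bundle. Choose rational $\lambda_d$ as in the definition of $\tau$, and $\delta>0$, such that $\Lambda=\sum1/\lambda_d$ satisfies $(1+\delta)\Lambda<t_0$. Fix $\rho\in H^0(S,L)$ with $\rho(x)\ne0$.

STEP 1: *A linear system on each subvariety.* Let $Z\ni x$ have dimension $d\ge1$. Put $W=H^0(Z,mL)$ and $r=\dim W$. We define two numbers $\mu$ and $\nu$.

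Give $a\in\mathbb N^d$ the weight $\sum_{i\le d}a_i/\lambda_i$. Let $mr\mu$ be the least total weight of $r$ distinct points of $\mathbb N^d$. Since $L^d\cdot Z\ge\lambda_1\cdots\lambda_d$, the number $r$ is asymptotically at least the number of points of weight $\le m$. Hence $\liminf_{m\to\infty}\mu\ge d/(d+1)$.

Choose $l_0$ such that, for $l\ge l_0$, the sheaf $I_Z\otimes lL$ is globally generated and $H^0(S,lL)\to H^0(Z,lL)$ is onto. Filter $W$ by the subspaces $\rho^{m-l}H^0(Z,lL)$, for $l_0\le l\le m$. The *level* of a nonzero section is the least $l$ whose subspace contains it. If $\sigma$ has level $l$, then $\mathfrak b(\sigma)$ is generated near $x$ by sections of $lL$ on $S$. Let $mr\nu$ be the sum of the levels of an adapted basis. Since $h^0(Z,lL)$ grows like $l^d$, we have $\nu\to d/(d+1)$.

For each $Z$ we fix $m$ so large that $r\ge2$ and
$$\nu\le(1+\delta)\mu.\tag{2}$$

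STEP 2: *A chain of centres.* We construct subvarieties $S=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_K=\{x\}$ and rational numbers $\theta_0,\dots,\theta_{K-1}\ge0$. The objects attached to $Z_j$ in Step 1 carry the index $j$.

A *$k$-ideal* is a $\mathbb Q$-ideal
$$\mathfrak c=\mathcal O(-B_0)\cdot\prod_{j<k}\mathfrak b_j^{\,\theta_j/(m_jr_j)},$$
where $\mathfrak b_j$ is the ideal of a basis or of a flag of $W_j$. Let $\Sigma_k(u)$ be the maximum of $u(\mathfrak c)$ over all $k$-ideals. By Lemma 1.3 it is attained by suitable flags, and by any bases adapted to $u$. We require:

- (i) every $k$-ideal is lc at $x$;
- (ii) if $k\ge1$, some valuation $v_k$ with centre $Z_k$ has $A(v_k)=\Sigma_k(v_k)$.

These hold for $k=0$. Suppose they hold for $k$ and that $Z_k\ne\{x\}$. Let $\theta_k$ be the minimum of
$$\operatorname{lct}_x\big(\mathfrak c;\ \mathfrak b_F^{1/(m_kr_k)}\big)$$
over all $k$-ideals $\mathfrak c$ made from flags and all flags $F$ of $W_k$. The minimum exists by Fact 1.1(2). It is finite because some nonzero section vanishes at $x$. By Lemma 1.3, (i) holds for $k+1$.

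Let $v_{k+1}$ compute the minimum, and let $Z_{k+1}\ni x$ be its centre. Then (ii) holds. Since $v_{k+1}(\mathfrak b_F)>0$, the centre lies in the zero set of a nonzero section on $Z_k$. So $Z_{k+1}\subsetneq Z_k$, and the construction ends.

STEP 3: *We prove that $\sum_k\theta_k\mu_k\le\Lambda$.* By Fact 1.1(1) and the properness of flag varieties, there is a neighbourhood $\Omega\subseteq S_{reg}$ of $x$ on which all $k$-ideals are lc, for all $k$.

Shrink $\Omega$ so that it has étale coordinates $y_1,\dots,y_n$. After a general linear change, $y_1,\dots,y_{d_k}$ are étale coordinates on a dense open set $Z_k^\circ\subseteq Z_k\cap\Omega$, for every $k<K$.

For $z\in\Omega$, and a positive integer $e$ with all $e\lambda_i$ integral, put
$$\mathfrak a_{z,e}=\big((y_i-y_i(z))^{e\lambda_i}:\ 1\le i\le n\big).$$
Define the deficit
$$b_k(z)=\inf\{A(u)-\Sigma_k(u)\}\ \ge 0,$$
over the valuations $u$ with centre $z$ such that $u(y_i-y_i(z))\ge1/\lambda_i$ for all $i$.

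For rational $\beta>0$, we have $b_k(z)<\beta$ exactly when $\mathfrak c\cdot\mathfrak a_{z,e}^{\beta/e}$ is not lc at $z$ for some $k$-ideal $\mathfrak c$ made from flags. By Fact 1.1(1) and properness again,
$$\{z\in\Omega: b_k(z)<\beta\}\ \text{ is closed.}\tag{3}$$

Put $\beta_k=\Lambda-\sum_{j<k}\theta_j\mu_j$. We claim that
$$b_k(z)\le\beta_k\quad\text{for all }z\in Z_k\cap\Omega.\tag{4}$$
For $k=0$, use the monomial valuation with weights $1/\lambda_i$.

Assume (4) for some $k<K$, and let $z\in Z_k^\circ$. Expand the sections in $W_k$ in the coordinates $y_i-y_i(z)$, $i\le d_k$, and order the monomials compatibly with the weight. Choose a basis $(\sigma_i)$ with distinct lowest monomials, of weights $w_i$. Then $\sum w_i\ge m_kr_k\mu_k$. Take $e\ge\max w_i$.

Let $\beta>\beta_k$. Choose $u$ as in the definition of $b_k(z)$, with $A(u)-\Sigma_k(u)<\beta$. Form a $k$-ideal $\mathfrak c$ from bases adapted to both $u$ and $v_k$. It is lc at $z$, and it satisfies $\operatorname{lct}_z(\mathfrak c;\mathfrak a_{z,e})<\beta/e$. If $k\ge1$, it has $Z_k$ as an lc centre. Therefore
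$$\operatorname{lct}_z(\mathfrak c;\mathfrak a_{z,e}+I_{Z_k})<\beta/e,$$
by Lemma 1.2 if $k\ge1$, and trivially if $k=0$.

So there is a valuation $u'$ with centre $z$ such that
$$u'(y_i-y_i(z))\ge1/\lambda_i,\qquad u'(I_{Z_k})\ge e,\qquad A(u')-\Sigma_k(u')<\beta.$$
At $z$, the ideal $\mathfrak b(\sigma_i)$ lies in the ideal generated by $I_{Z_k}$ and the monomials of weight at least $w_i$. Hence $u'(\mathfrak b(\sigma_i))\ge w_i$, and
$$\Sigma_{k+1}(u')\ge\Sigma_k(u')+\theta_k\mu_k.$$
Letting $\beta\to\beta_k$ gives $b_{k+1}(z)\le\beta_{k+1}$ on $Z_k^\circ$. By (3), the same inequality holds on all of $Z_k\cap\Omega$, including its singular points. This proves (4) for $k+1$.

In particular $0\le b_K(x)\le\beta_K$, which is the assertion of this step.

STEP 4: *The divisor.* Form a $K$-ideal from bases adapted both to $v_K$ and to the filtration by level. It is lc at $x$, and $\{x\}$ is an lc centre.

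Near $x$, each factor $\mathfrak b(\sigma)$ is the base ideal of a linear system in $|lL|$, where $l$ is the level of $\sigma$. Replace it by the average of many general members of that system. By Bertini's theorem both properties are preserved. We obtain $B_0+D$ with $D\sim_{\mathbb Q}tL$. By (2) and Step 3,
$$t=\sum\theta_k\nu_k\le(1+\delta)\Lambda<t_0.\qquad\square$$

*Proof of Theorem 2.1.* By (1) and Proposition 2.4, the following holds whenever $B_0$ is lc at $x_j$. There is an effective $D$, with $L_j-D$ ample, such that $B_0+D$ is lc at $x_j$ and has $\{x_j\}$ as an lc centre.

We claim that for each $k\le q$ there are an effective $B$ and an index $j\le k$ such that:

- $L_1+\dots+L_k-B$ is ample;
- $B$ is lc at $x_j$, with $\{x_j\}$ as an lc centre;
- $B$ is not lc at $x_i$ for $i\le k$, $i\ne j$.

The case $k=1$ has just been seen. Suppose that $B$ works for $k$. If it is not lc at $x_{k+1}$, it works for $k+1$. Otherwise add a small multiple of a divisor through $x_j$ which misses $x_{k+1}$. The sum is lc at $x_{k+1}$ but not at $x_1,\dots,x_k$. Apply the first paragraph to it at $x_{k+1}$. This proves the claim.

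Let $G$ be a general hyperplane section through $x_j$, and replace $B$ by $(1-\delta')B+\delta G$, with $0<\delta'\ll\delta\ll1$. Now $\mathcal J(B)$ vanishes at $x_1,\dots,x_k$, and $x_j$ is an isolated zero. By Lemma 2.3, there are sections with any prescribed value at $x_j$ which vanish at the other $x_i$, $i\le k$.

After renumbering, this applies to every nonempty subset of the points. Surjectivity follows by induction on the size of the subset. $\square$

## 3. Applications

**Corollary 3.1.** *In the setting of Theorem 2.1, suppose that $\sum L_j=mL$, with $L$ a nef and big Cartier divisor. If $m>nq$, then $g_*N$ separates any $q$ points of $U\setminus\mathbf B_+(L)$.*

*Proof.* Use the divisors $(m/q)L$ in place of the $L_j$. $\square$

**Corollary 3.2.** (Cf. [dC, §4], where $m$ is quadratic in $n$.) *Let $S$ be nonsingular, $E$ a nef vector bundle and $L$ an ample line bundle. Then $K_S\otimes E\otimes\det E\otimes L$ is generated at every $x$ with $\tau(L,x)<1$. In particular, $K_S\otimes E\otimes\det E\otimes L^{\otimes m}$ is globally generated for $m\ge n+1$.*

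*Proof.* As in [dC], take $Y=\mathbb P(E)$ and $M=\mathcal O_Y(\operatorname{rk}E+1)$. $\square$

The next application uses unequal $\lambda_d$. Below, $\pi$ runs over all surjective homomorphisms $\mathbb Z^n\to\mathbb Z^d$, $1\le d\le n$.

**Corollary 3.3.** *Let $C\subset\mathbb R^n$ be a convex body with $d!\operatorname{vol}(\pi C)\ge\lambda_1\cdots\lambda_d$ for all $\pi$, where $\lambda_d>0$ and $\sum1/\lambda_d<1$. Then $C$ has an interior lattice point.*

*Proof.* After decreasing the $\lambda_d$ slightly, we may replace $C$ by a rational polytope $P\subseteq C$. Define $S$, $L$ and $N$ from $P$ as in Example 2.2.

Let $Z$ be a $d$-dimensional subvariety meeting the torus. Choose $d$ coordinates which are algebraically independent on $Z$, and extend their lexicographic valuation to $\mathbb C(Z)$. The values of the characters form a lattice of rank $d$, and this defines a surjection $\pi$.

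Characters with distinct values are linearly independent on $Z$. So, for large and divisible $k$,
$$h^0(Z,kL)\ge\#\,\pi(kP\cap\mathbb Z^n)\ge(1-o(1))\,k^d\operatorname{vol}(\pi P).$$
Hence $L^d\cdot Z\ge\lambda_1\cdots\lambda_d$. Theorem 2.1, applied at a point of the torus, gives $H^0(N)\ne0$. $\square$

Let $\operatorname{cov}(C)$ be the least $t$ with $tC+\mathbb Z^n=\mathbb R^n$. Apply the corollary to the translates of $tC$, with $\lambda_d$ proportional to $d$. This gives
$$\operatorname{cov}(C)\le h_n\cdot\sup_\pi\operatorname{vol}(\pi C)^{-1/d}.$$
Equality holds for the simplex of Example 2.2 with $\lambda_d=d$. Kannan and Lovász [KL] proved the inequality with $n$ in place of $h_n$. The conjecture named after them predicts $O(\log n)$, and Reis and Rothvoss [RR] obtained $O(\log^3n)$.

## 4. Better bounds for higher jets

De Cataldo's hypothesis reads $n/\epsilon+s/\epsilon<1$. At general points we replace its first term by $h_n\tau$.

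**Theorem 4.1.** *Keep the data 1–5 of Theorem 2.1. Let $s_1,\dots,s_q\ge0$ be integers such that, for every $j$ and very general $x$,*
$$h_n\,\tau(L_j,x)+\frac{s_j}{\epsilon(L_j,x)}<1.$$
*Then, for general $x_1,\dots,x_q$, the map $H^0(Y,N)\to\bigoplus_jg_*N\otimes\mathcal O_S/\mathfrak m_{x_j}^{s_j+1}$ is surjective.*

The proof uses Frobenius powers $\mathfrak m^{[p]}$, in the spirit of [MS], and two standard facts about a nonsingular point.

- (F1) In characteristic $p$, if $f\notin\mathfrak m_x^{[p]}$, then $u(f)\le(p-1)A(u)$ for every valuation with centre $x$. This is Fedder's criterion together with [HW].
- (F2) In characteristic zero, let $c<\operatorname{lct}_x(f)$. Then $f^{\lfloor cp\rfloor}\notin\mathfrak m_x^{[p]}$ in all closed fibres over a dense open subset of the base of a model. This follows from [HY], since $f^e\in\mathfrak m_x^{[p]}$ bounds the $F$-pure threshold by $e/p$.

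**Lemma 4.2.** *Let $L$ be a very ample line bundle, $x$ very general, and $t_1>\tau(L,x)$. For all large primes $p$, all $m\ge t_1p$ and all $j$, the map $H^0(S,mL)\to\mathcal O_x/\mathfrak m_x^{j+1}$ has rank at least*
$$\#\{a\in\mathbb N^n:\ |a|\le j,\ \max a_i<p\}.$$

*Proof.* Let $S$ and $L$ be defined over a finitely generated ring $R_0\subset\mathbb C$, and take $x$ to be generic over $R_0$. Proposition 2.4, with $B_0=0$, gives $D=\frac1r\operatorname{div}f$, where $f\in H^0(rtL)$ and $t<t_1$. It is lc at $x$, and some prime divisor with centre $x$ defines a valuation $v$ with $v(f)=rA(v)$.

Choose local coordinates $z_i$ at $x$ which are ratios of sections of $L$ with a common denominator. Spread all this out over a finitely generated ring $R\supseteq R_0$. Fix $\delta>0$ with $t+\delta A(v)<t_1$.

After localizing $R$, (F2) gives $f^e\notin\mathfrak m_x^{[p]}$ in every closed fibre, where $e=\lfloor(1-\delta)p/r\rfloor$. So some $z^af^e$ generates the socle of $\mathcal O_x/\mathfrak m_x^{[p]}$. By (F1), $|a|\le(\delta p+r)A(v)$. For large $p$ we get $ert+|a|\le m$, so the socle lies in the image of $H^0(mL)$.

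Since $x$ is generic, its specializations fill a dense open subset of the model of $S$ over $R_0$. So for every large $p$ there is a reduction $\bar S$ over $\overline{\mathbb F}_p$ on which the socle lies in the image at all points of a dense open set.

Suppose that $H^0(\bar S,mL)\otimes\mathcal O\to F_*(mL)$ is not generically surjective, where $F$ is the Frobenius morphism. Then some nonzero rational homomorphism $F_*(mL)\to\mathcal O$ kills all sections. At a general point it generates the invertible $F_*\mathcal O$-module $\mathcal Hom(F_*(mL),\mathcal O)$, so it does not kill the socle. This is a contradiction.

Thus $H^0(\bar S,mL)$ surjects onto $\mathcal O/\mathfrak m^{[p]}$ at a general point, and the rank bound holds there. For large $m$, the space $H^0(mL)$ commutes with reduction. Semicontinuity of the rank gives the bound at the generic point $x$. $\square$

**Proposition 4.3.** *Let $L$ be ample, $x$ very general, and $t_0>h_n\tau(L,x)$. There is an effective $D\sim_{\mathbb Q}tL$, with $t<t_0$, which is lc at $x$ and has multiplicity $n$ there.*

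*Proof.* We may assume that $L$ is a very ample line bundle. Trivialize it near $x$ by a global section. Filter $\mathcal O_x/\mathfrak m_x^{j+1}$ by the images of the spaces $H^0(mL)$, and also by the powers of $\mathfrak m_x$. Choose a basis adapted to both filtrations.

Lift the basis to sections $\sigma_i\in H^0(m_iL)$, with $m_i$ minimal, and let $e_i$ be their orders at $x$. Put
$$D=\frac n{\sum e_i}\sum\operatorname{div}\sigma_i,\qquad t=n\,\frac{\sum m_i}{\sum e_i}.$$
Then $\operatorname{mult}_xD=n$.

We show that $D$ is lc at $x$. Let $W$ be the space of forms of degree $e\ge1$ on $\mathbb A^n$, and let $r=\dim W$. Consider the flags $F$ of $W$ for which $\mathfrak b_F^{n/(er)}$ is not lc at the origin. They form a closed set, stable under the torus. If this set were nonempty, it would contain a monomial flag. But for such a flag $\mathfrak b_F$ contains $(z_1\cdots z_n)^{er/n}$, so $\mathfrak b_F^{n/(er)}$ is lc.

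By Lemma 1.3, every basis of $W$, scaled to have total degree $n$, is therefore lc. The tangent cone of $D$ is a convex combination of such divisors. Hence it is lc, and so is $D$, by semicontinuity.

It remains to bound $t$. Choose $\tau(L,x)<t_1<t_2<t_0/h_n$. For large $m$ there is a prime between $m/t_2$ and $m/t_1$. So Lemma 4.2 gives a constant $c$, independent of $j$, with
$$\sum m_i\le\sum_{|a|\le j}\big(t_2\max_ia_i+c\big),\qquad\text{while}\qquad\sum e_i=\sum_{|a|\le j}|a|.$$
On the simplex $\{a\ge0,\ \sum a_i=1\}$ the mean of $\max a_i$ is $h_n/n$. Hence $\limsup_{j\to\infty}t\le t_2h_n<t_0$. $\square$

*Proof of Theorem 4.1.* Fix $j$ and a very general $x$. Write $L=L_j$ and $s=s_j$, and apply Proposition 4.3 to the ample divisor $L_\delta$ of (1). This gives $D$.

For rational $\gamma>(s+\delta n)/\epsilon(L_\delta,x)$, the class $\gamma L_\delta-(s+\delta n)E_x$ is ample on the blow-up of $x$, where $E_x$ is the exceptional divisor. A general member of a large multiple gives $G\sim_{\mathbb Q}\gamma L_\delta$ of multiplicity $s+\delta n$ at $x$. Put
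$$B=(1-\delta)D+G+\delta E.$$
It is klt in a punctured neighbourhood of $x$. Its multiplicity at $x$ is $n+s$, so $\mathcal J(B)\subseteq\mathfrak m_x^{s+1}$. By the hypothesis, the choices can be made with $L-B$ ample.

Choose the points $x_j$ and the corresponding divisors $B_j$ successively, with $x_j$ outside $B_1,\dots,B_{j-1}$. Apply Lemma 2.3 to $B_1+\dots+B_j$. It gives sections with any prescribed $s_j$-jet at $x_j$ and with zero $s_i$-jet at $x_i$ for $i<j$. So the map is surjective for this tuple, and hence for a general one. $\square$

To make the hypothesis numerical we need a variant of the bounds in [EKL] and [Ba]. The chains of curves in its proof are those of [EKL].

**Lemma 4.4.** *Let $L$ be nef and big, let $\mathcal B$ be a countable union of proper closed subsets of $S$, and let $c>0$. Suppose that $L^d\cdot Z\ge d!\,c^d$ for all subvarieties $Z\not\subseteq\mathcal B$, where $d=\dim Z\geq1$. Then $\epsilon(L,x)\ge c$ for very general $x$.*

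*Proof.* Call a subvariety $X$ *covered* if there exist:

- a smooth projective family $\pi:\mathcal C\to T$ of connected curves, and a dominant morphism $a:T\to X$;
- a morphism $b:\mathcal C\to X$, nonconstant on the fibres;
- a relative effective divisor $P$ of degree $k>0$ on which $b=a\pi$, such that $b^*L$ has degree $e<ck$ on the fibres.

If the lemma fails, then $S$ is covered, because the Hilbert scheme has countably many components. Choose a covered $X\not\subseteq\mathcal B$ of least dimension $d$. Let $\mathcal C^\circ$ be the locus where $b$ is a smooth map to $X_{reg}$. Shrink $T$ so that $a$ is a smooth map to $X_{reg}$ and $\mathcal C^\circ$ meets every fibre.

Fix $x_0\in a(T)\setminus\mathcal B$. Put $\Gamma_0=\{x_0\}$ and $\Gamma_{i+1}=b(\mathcal C^\circ\cap\pi^{-1}a^{-1}\Gamma_i)$. Let $Z\subseteq\overline{\Gamma_i}$ be a subvariety through $x_0$. The curves over a component of $a^{-1}Z$ sweep out a subvariety $Z'$ with $Z\subseteq Z'\subseteq\overline{\Gamma_{i+1}}$. If $Z'=Z$, then $Z$ is covered, so $Z=X$. Therefore $\Gamma_d$ is dense in $X$.

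Reduce modulo a large prime $p$. Let $mL$ be Cartier, with $me<pk$, and suppose that $\sigma\in H^0(X,mL)$ lies in $\mathfrak m_{a(t)}^{[p]}$. For $f\in\mathfrak m_{a(t)}$, the function $b^*f-\pi^*a^*f$ vanishes on $P$. Taking $p$-th powers shows that $b^*\sigma$ vanishes on $pP$ over $\operatorname{Spec}\mathcal O_t/\mathfrak m_t^{[p]}$. For degree reasons it vanishes identically over that scheme. By smoothness, $\sigma\in\mathfrak m_{b(y)}^{[p]}$ for all $y\in\mathcal C^\circ$ over $t$.

So a section in $\mathfrak m_{x_0}^{[p]}$ vanishes on $\Gamma_d$, and is zero. Hence $h^0(X,mL)\le p^d$, and by semicontinuity this also holds in characteristic zero. Letting $p\to\infty$ gives $L^d\cdot X\le d!\,(e/k)^d<d!\,c^d$, a contradiction. $\square$

**Corollary 4.5.** *Keep the data 1–5, with $q=1$. Then $g_*N$ generates $s$-jets at a general point in each of the following cases.*

1. *$L_1^d\cdot Z\ge d!\,c^d$ for all $Z$ through a very general point, where $c>s+h_n^2$.*
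2. *$L_1=mL$, with $L$ a nef and big Cartier divisor, and $m>s\,(n!)^{1/n}+n\,h_n$.*

*Proof.* In the first case, $\tau\le h_n/c$, and Lemma 4.4 gives $\epsilon\ge c$. In the second, $\tau\le n/m$ and $\epsilon\ge m\,(n!)^{-1/n}$. Apply Theorem 4.1. $\square$

**Remark 4.6.** The second bound is about $ns/e+n\log n$, compared with $ns+n^2$ in [dC]. In the first, Example 2.2 shows that $c=s+h_n$ does not suffice, so the coefficient of $s$ is optimal.

**Remark 4.7.** The ideal statement would have the hypothesis $\tau+s/\epsilon<1$, which would be sharp by Example 2.2. Theorem 2.1 proves it for $s=0$. For $s\ge1$ we have neither a proof nor a counterexample.
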